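\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\fl#1{\left\lfloor#1\right\rfloor}
\def\rf#1{\left\lceil#1\right\rceil}
\def\mand{\qquad \mbox{and} \qquad}

\begin{document}

\title[Very short bilinear Kloosterman sums]{Cancellations in very short
bilinear Kloosterman sums to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving for bilinear sums with the Kloosterman fractions
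$am\overline n/q$, for every modulus $q$, when $m$ and $n$ run over
arbitrarily placed intervals of length $q^\varepsilon$. The bound remains
nontrivial for intervals of length $\exp((\log q)^{1/2+\varepsilon})$, and
it extends to general rational functions of $n$ with a pole. In particular,
incomplete Kloosterman sums of length $q^\varepsilon$ have a power saving for
almost all numerators from any interval of length $q^\varepsilon$.
We also show that complete Kloosterman sums modulo a large power $q$ of a
fixed odd prime change sign, and visit any prescribed subinterval of their
range, among the first $O((\log q)^4)$ arguments.
The proofs use Pad\'e approximations and Hankel determinants instead of mean
value theorems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $q$ be a positive integer. We put $e(x)=e^{2\pi i x}$ and write
$\overline n$ for the inverse of $n$ modulo $q$. We are interested in the
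complete and the incomplete Kloosterman sums
$$
\cK(m,n;q)=\frac{1}{q^{1/2}}\sideset{}{^*}\sum_{b\bmod q}
e\left(\frac{mb+n\overline b}{q}\right)
$$
and
$$
K_{\cN}(a,b;q)=\sideset{}{^*}\sum_{n\in\cN}
e\left(\frac{a\overline n+bn}{q}\right).
$$
Here and below, $\sum^*$ indicates that the terms in which an inverse does not
exist are omitted. The letters $\cM$ and $\cN$ always denote intervals of $M$
and $N$ consecutive integers, which may be located anywhere.

A basic question about both kinds of sums is how little averaging is needed to
produce cancellations. Liu, Shparlinski and Zhang~\cite{LSZ} have shown that
for $q=p^k$, with $p$ an odd prime, $\gcd(a,p)=1$ and $k$ large in terms of
$\lambda$, bilinear forms in $\cK(mn,a;q)$ over initial intervals of length
$q^\lambda$ admit the saving $q^{-c\lambda^3}$. From this they have deduced
cancellations over prime arguments. Their method rests on $p$-adic expansions
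and the Vinogradov mean value theorem, so it is tied to the shape of $q$.
For prime moduli much longer ranges are required, see~\cite{BP,FKMS} for
recent results.

Here we obtain an estimate of this type, with the saving $q^{-c\lambda^2}$, for
\emph{every} modulus and \emph{all} intervals, in the case of the bilinear sums
\begin{equation}
\label{eq:model}
\sum_{m\in\cM}\ \sideset{}{^*}\sum_{n\in\cN}\alpha_m\beta_n
e\left(\frac{am\overline n}{q}\right),\qquad \gcd(a,q)=1.
\end{equation}
These sums control $K_\cN(a,b;q)$ on average over the numerator.
Hooley's Hypothesis~$R^*$, see~\cite{Hoo}, predicts a power saving for
$K_\cN(a,b;q)$ as soon as $N\ge q^\varepsilon$, while the Weil bound needs
$N\ge q^{1/2+\varepsilon}$.

For prime $q$, the sums~\eqref{eq:model} and related congruences have been
studied by Shparlinski~\cite{Shp1,Shp2}, D\'iaz and Garaev~\cite{DG}, and Garaev
and Shparlinski~\cite{GS1}. The bound of Bourgain and
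Garaev~\cite[Theorem~1]{BG} for equal sums of reciprocals, together with the
H\"older inequality, gives a power saving in~\eqref{eq:model} when
$$
MN^2\ge q^{1+\varepsilon}\mand M,N\ge q^\varepsilon.
$$
The method of Karatsuba~\cite{Kar} treats some very short sums of
reciprocals, but only over intervals starting at the origin. For arbitrary
intervals of length $q^\varepsilon$, the multilinear estimates of~\cite{BG}
need a number of variables of order $\varepsilon^{-1/2}$. We do not know of any
published nontrivial bound for~\eqref{eq:model} with $q$ prime and arbitrary
intervals of length $q^\varepsilon$.

We also return to the complete sums modulo $p^k$ considered in~\cite{LSZ}. Methods
of Vinogradov--Korobov type need about $\exp((\log q)^{2/3})$ values of $n$ before
they say anything about the distribution of $\cK(n,a;q)$. We show that
$O((\log q)^4)$ values already suffice to reach every part of $[-2,2]$.

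\subsection{Main results}
We write $U\ll V$ or $U=O(V)$ if $|U|\le CV$ for some constant $C$, and we list
as subscripts the parameters on which $C$ may depend. The distance from
$x$ to the nearest integer is denoted by $\|x\|$.

We call a fraction $f=g/h$, with $g,h\in\Z[T]$, \emph{$d$-admissible
modulo $q$} if
\begin{itemize}
\item $g$ and $h$ have degree at most $d$, and $h$ is monic and not constant;
\item the ideal $(g,h,q)$ of $\Z[T]$ contains an integer $\rho$ with
$1\le\rho\le q^{1/5}$.
\end{itemize}
For $\gcd(h(n),q)=1$ we interpret $f(n)$ as $g(n)\overline{h(n)}$. The basic
example is $f=a/T$ with $\gcd(a,q)=1$. If $q$ is prime, then every rational
function modulo $q$ of degree at most $d$, other than a polynomial, can be
written as a $d$-admissible fraction.

For complex weights $\cA=\{\alpha_m\}_{m\in\cM}$ and
$\cB=\{\beta_n\}_{n\in\cN}$ we put
$$
S_{f,q}(\cA,\cB;\cM,\cN)=\sum_{m\in\cM}\ \sideset{}{^*}\sum_{n\in\cN}
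\alpha_m\beta_n e\left(\frac{mf(n)}{q}\right).
$$
We assume in what follows that $q\ge16$ and $2\le M,N\le q$. We define
\begin{equation}
\label{eq:ru}
r=\frac{\log q}{\log M},\qquad
u=\frac{1}{\log\log q}\min\left\{\log N,\frac{(\log M)^2}{\log q}\right\}
\end{equation}
and
$$
\Delta=r\,u^{-u/(7200d)}.
$$

\begin{theorem}
\label{thm:bilinear}
For any modulus $q$, any $f$ which is $d$-admissible modulo $q$, and any
intervals $\cM$ and $\cN$, we have
$$
S_{f,q}(\cA,\cB;\cM,\cN)\ll_d
\left(\sum_{m\in\cM}|\alpha_m|^2\right)^{1/2}
\left(\sum_{n\in\cN}|\beta_n|^2\right)^{1/2}(MN\Delta)^{1/2}.
$$
\end{theorem}

We single out three ranges of the parameters.

\begin{cor}
\label{cor:ranges}
Let $f$ be $d$-admissible modulo $q$, let $|\alpha_m|,|\beta_n|\le1$, and
fix $0<\lambda<1$ and $0<\varepsilon<1/2$.
\begin{itemize}
\item[(i)] If $M,N\ge q^\lambda$, then for an absolute constant $c>0$ we have
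$$
S_{f,q}(\cA,\cB;\cM,\cN)\ll_{d,\lambda}MNq^{-c\lambda^2/d}.
$$
\item[(ii)] If $M,N\ge\exp((\log q)^{1/2+\varepsilon})$, then
$$
S_{f,q}(\cA,\cB;\cM,\cN)\ll_{d,\varepsilon}MN\exp(-(\log q)^\varepsilon).
$$
\item[(iii)] If $d$ is fixed, $M\ge q^\lambda$ and $\log N/\log\log q\to\infty$, then
$$
S_{f,q}(\cA,\cB;\cM,\cN)=o(MN).
$$
The condition on $N$ is sharp: for every fixed $\kappa\ge1$ this bound is false
in general for $N=\fl{(\log q)^\kappa}$.
\end{itemize}
\end{cor}

The weights may be supported on primes. So, for example,
Corollary~\ref{cor:ranges}~(ii) gives cancellations in the sums of
$e(a\overline\ell/q)$ over primes $\ell\le N$, for almost all $a\in\cM$.
Furthermore, by Lemma~\ref{lem:explicit} below, the same upper bounds hold for
bilinear forms in the complete sums $\cK(m^2,a\overline n^2;p^k)$, where
$p\nmid 2amn$, for every $k\ge2$.

Next, we obtain a weak form of Hooley's hypothesis for almost all numerators from
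any very short interval.

\begin{cor}
\label{cor:Hooley}
There is an absolute constant $c>0$ such that for any modulus $q$, any fixed
$0<\lambda<1$ and any intervals $\cM$, $\cN$ with $M,N\ge q^\lambda$, we have
$$
\sum_{a\in\cM}\max_{b\in\Z}|K_\cN(a,b;q)|^2\ll_\lambda MN^2q^{-c\lambda^2}.
$$
\end{cor}

All of these estimates come from the following bound for the number of points
on the graph of $f$ in a box. Its main feature is that it gives a power saving
for boxes with sides $q^\varepsilon$ and $q^{1-\varepsilon}$.

\begin{theorem}
\label{thm:box}
Let $f$ be $d$-admissible modulo $q$, and let $\cI\subseteq\R/\Z$ be an arc of
length $1/M$. Then for any interval $\cN$ we have
$$
\#\{n\in\cN~:~\gcd(h(n),q)=1,\ f(n)/q\in\cI\}\ll_d N\Delta.
$$
\end{theorem}

Our last result concerns the complete sums, and holds for each individual $a$.

\begin{theorem}
\label{thm:least}
For every $0<\eta\le4$ there is a constant $k_0(\eta)$ with the following
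property. Let $q=p^k$, with $p$ an odd prime and $k\ge k_0(\eta)$, and let
$\gcd(a,p)=1$. Then every closed interval $\cI\subseteq[-2,2]$ of length $\eta$
contains a value $\cK(n,a;q)$ with
$$
1\le n\ll_\eta p^8k^4.
$$
In particular, for fixed $p$ and large $k$, the sums $\cK(n,a;q)$ take both
signs for $1\le n\ll_p(\log q)^4$.
\end{theorem}

We should also say what is not proved here. We do not bound an individual sum
$K_\cN(a,b;q)$ of length $q^\varepsilon$. Also, Theorem~\ref{thm:least} gives
density rather than equidistribution, so it does not extend the range in which the
sums of $\cK(\ell,a;q)$ over primes $\ell$, studied in~\cite{LSZ}, are known
to cancel.

To prove Theorem~\ref{thm:box} we turn a congruence into an equation and then count
divisors. This general scheme is familiar from the work of Cilleruelo and
Garaev~\cite{CG}, where both sides of the box are small. To allow a side of
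length $q^{1-\varepsilon}$, we first multiply $g$ and $h$ by an auxiliary
polynomial of large degree. Pad\'e approximations play a similar role for
integer points near real curves in the work of Halberstam and Roth~\cite{HR}
and of Filaseta and Trifonov~\cite{FT}, and our identity~\eqref{eq:key}
resembles the key equation of Welch--Berlekamp decoding. Lattice constructions
for modular inverses also appear in cryptanalysis, see~\cite{BHH} and
especially~\cite{XSHWP}, where a heuristic algorithm uses only a small
proportion of the leading bits. The proof of Theorem~\ref{thm:least} adapts the Hankel
determinant argument of Pisot~\cite{Pis}. The example in
Corollary~\ref{cor:ranges}~(iii) is a variant of a construction of Garaev and
Shparlinski~\cite{GS2}.

\section{Preliminaries}

\subsection{Some facts about exponential sums}

Kloosterman sums modulo proper prime powers can be evaluated as follows,
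see~\cite[Equation~(12.39)]{IwKow}.

\begin{lemma}
\label{lem:explicit}
Let $q=p^k$, with $p$ an odd prime and $k\ge2$, and let $p\nmid an$. If $an$ is a
quadratic nonresidue modulo $p$, then $\cK(n,a;q)=0$. If
$an\equiv z^2\bmod q$, then
$$
\cK(n,a;q)=2\left(\frac zp\right)^k
\Re\left(\vartheta_q\, e\left(\frac{2z}{q}\right)\right),
$$
where $\vartheta_q\in\{1,i\}$ depends only on $q$.
\end{lemma}

We also use a standard form of the large sieve inequality.

\begin{lemma}
\label{lem:sieve}
Let $\{\theta_n\}$ be a finite family of points of $\R/\Z$, and suppose that every
arc of length $1/M$ contains $\theta_n$ for at most $Z$ indices $n$. Then
$$
\sum_{m\in\cM}\left|\sum_n\beta_ne(m\theta_n)\right|^2\ll MZ\sum_n|\beta_n|^2.
$$
\end{lemma}

\begin{proof}
Fix $m_0\in\cM$ and put $w(m)=\max\{0,1-|m-m_0|/(2M)\}$. Then $w\ge1/2$ on $\cM$,
and the formula for the Fej\'er kernel gives
$$
\sum_{m\in\Z}w(m)e(m\theta)\ll\frac{M}{1+M^2\|\theta\|^2}.
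$$
We insert the weight $w$, open the square and use
$2|\beta_n\beta_{n'}|\le|\beta_n|^2+|\beta_{n'}|^2$. It remains to note that
$$
\sum_{n'}\frac{1}{1+M^2\|\theta_n-\theta_{n'}\|^2}\ll Z
$$
for each $n$.
\end{proof}

\subsection{Polynomial values dividing a given integer}

In our application the integer $\Omega$ below can be far too large for the
usual bound on the divisor function to be useful. Throughout this subsection,
$\Omega$ and $H$ are positive integers and
\begin{equation}
\label{eq:Lv}
L\ge\max\{3,\log\Omega,\log H\},\qquad v=\frac{\log H}{\log L}\ge2.
\end{equation}
In particular, $v\le L$ and $H=L^v\ge v^v$.

\begin{lemma}
\label{lem:gcd}
For any integer $b$ we have
$$
\#\{1\le n\le H~:~\gcd(n-b,\Omega)\ge H^{1/2}\}\ll Hv^{-v/5}.
$$
\end{lemma}

\begin{proof}
The integer $\Omega$ has $O(L)$ prime divisors. Hence the number of $n\le H$ for
which $\gcd(n-b,\Omega)$ has a prime divisor exceeding $H^{1/2}$ is
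$$
\ll LH^{1/2}=HL^{1-v/2}\le Hv^{1-v/2}\ll Hv^{-v/5}.
$$
For each of the remaining $n$ to be counted, by multiplying prime factors one at
a time we find a divisor $w$ of $\gcd(n-b,\Omega)$ with $H^{1/2}\le w\le H$.

We now use Rankin's method. Put
$$
s=\frac{\log v}{2\log L}\in(0,1/2],
$$
and let $\psi$ be the nonnegative multiplicative function with
$\psi(\ell^j)=\ell^{(j-1)s}(\ell^s-1)$ for primes $\ell$ and $j\ge1$. Then
$$
H^{s/2}\le w^s=\sum_{t\mid w}\psi(t)\le
\sum_{\substack{t\mid\Omega,\ t\le H\\ t\mid n-b}}\psi(t).
$$
Summing over $n$, we see that the number of the remaining $n$ is at most
\begin{equation}
\label{eq:Rankin}
2H^{1-s/2}\sum_{t\mid\Omega}\frac{\psi(t)}{t}\le
2Hv^{-v/4}\prod_{\ell\mid\Omega}\left(1+\frac{\ell^s-1}{\ell-\ell^s}\right).
\end{equation}
Here $\ell-\ell^s\ge\ell/4$. For $\ell\le L$, convexity gives
$\ell^s-1\le L^s\log\ell/\log L$. Also, $\Omega$ has at most $L$ prime divisors
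$\ell>L$, and for them $\ell^{s-1}\le L^{s-1}$. So the Mertens estimate yields
$$
\sum_{\ell\mid\Omega}\frac{\ell^s-1}{\ell}\ll L^s=v^{1/2}.
$$
Thus the product in~\eqref{eq:Rankin} is $\exp(O(v^{1/2}))$, which proves the lemma.
\end{proof}

\begin{lemma}
\label{lem:divisors}
For any $D\in\Z[T]$ of degree $\delta\ge1$ we have
$$
\#\{1\le n\le H~:~D(n)\mid\Omega\}\ll\delta Hv^{-v/5}.
$$
\end{lemma}

\begin{proof}
After dividing $D$ by its content, we may assume that it is primitive. Let $\cT$
be the set to be counted, which we may assume to be nonempty.

Fix a prime $\ell\mid\Omega$, and let $\nu$ be an extension of the $\ell$-adic
valuation to $\overline\Q$. By the Gauss lemma, over $\overline\Q$ we can write
$$
D(T)=\prod_{i=1}^\delta(x_iT-y_i),\qquad \min\{\nu(x_i),\nu(y_i)\}=0.
$$
For $n\in\cT$ we then have $0\le\nu(x_in-y_i)\le\nu(\Omega)$. Let
$b_{i,\ell}$ be an element of $\cT$ at which $\nu(x_in-y_i)$ is largest. We claim
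that
$$
\nu(x_in-y_i)\le\nu(n-b_{i,\ell}),\qquad n\in\cT.
$$
Indeed, if $\nu(x_i)>0$, then $\nu(y_i)=0$ and the left hand side vanishes. If
$\nu(x_i)=0$, then the claim follows from the identity
$$
x_i(n-b_{i,\ell})=(x_in-y_i)-(x_ib_{i,\ell}-y_i).
$$

By the Chinese remainder theorem, there are integers $b_1,\ldots,b_\delta$ such that,
for each $\ell\mid\Omega$, we have $b_i\equiv b_{i,\ell}$ modulo the exact power of
$\ell$ dividing $\Omega$. Comparing valuations at each prime, we obtain
$$
|D(n)|\le\prod_{i=1}^\delta\gcd(n-b_i,\Omega),\qquad n\in\cT.
$$
All but $O(\delta H^{1/2})$ integers $n$ are at distance at least $H^{1/2}$ from
every complex root of $D$, and so satisfy $|D(n)|\ge H^{\delta/2}$. If such an $n$
belongs to $\cT$, then $\gcd(n-b_i,\Omega)\ge H^{1/2}$ for some $i$. Since
$H^{1/2}\le Hv^{-v/2}$, the result now follows from Lemma~\ref{lem:gcd}.
\end{proof}

\subsection{Pad\'e approximations modulo an integer}

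By the height of a polynomial we mean the largest absolute value of its
coefficients. The next lemma rewrites $g/h$ modulo $q$ as a fraction of larger
degree, with a very small denominator and a numerator slightly smaller than $q$.

\begin{lemma}
\label{lem:Pade}
Let $g/h$ be $d$-admissible modulo $q$. Let $A$ and $J\ge d$ be positive integers
with
$$
A^4\le q\mand A^J\ge q^d.
$$
Then there are $U,V,W\in\Z[T]$ with the following properties:
\begin{itemize}
\item[(i)] $U\equiv gW\bmod q$ and $V\equiv hW\bmod q$;
\item[(ii)] $V$ is nonzero, of degree less than $J$ and height at most $A^3$,
while $U$ is of degree less than $2J$ and height at most $q/A$;
\item[(iii)] $V$ does not divide $U$ in $\Q[T]$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $h$ is monic, each $V\in\Z[T]$ of degree less than $J$ has a unique
representation
$$
V=hW+R,\qquad W,R\in\Z[T],\quad\deg R<\deg h.
$$
The polynomials $W$ and $R$ depend linearly on $V$, and $\deg(gW)<J+d\le2J$.

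Split $\R/\Z$ into $A$ equal arcs. To each $V$ we attach the class of $R$ modulo
$q$, and the list of the arcs which contain the $2J$ coefficients of $gW/q$. There
are at most $q^dA^{2J}\le A^{3J}$ possibilities for these data, while there are
$(A^3+1)^J$ polynomials $V$ with coefficients in $\{0,1,\ldots,A^3\}$. So two of
them have the same data. For their difference $V$ we have $R\equiv0\bmod q$, and
$gW$ is congruent modulo $q$ to a polynomial $U$ of degree less than $2J$ and height
at most $q/A$. This proves~(i) and~(ii).

Now suppose that~(iii) fails. Write $V=tV_0$, where $V_0$ is primitive and
$1\le t\le A^3\le q^{3/4}$. By the Gauss lemma, $U=V_0G$ for some $G\in\Z[T]$
(possibly $G=0$). By~(i) we have $hU\equiv gV\bmod q$, that is,
$$
V_0(hG-tg)\equiv0\bmod q.
$$
As the content is multiplicative, this gives $tg\equiv hG\bmod q$.

By admissibility, $\rho\equiv g_1g+h_1h\bmod q$ for some $g_1,h_1\in\Z[T]$ and some
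integer $1\le\rho\le q^{1/5}$. Therefore
$$
t\rho\equiv h(g_1G+th_1)\bmod q.
$$
In $(\Z/q\Z)[T]$, a nonzero multiple of the monic polynomial $h$ has positive
degree. Hence $q\mid t\rho$, which is impossible as $1\le t\rho\le q^{19/20}$.
\end{proof}

\subsection{Square roots modulo a prime power}

Let $p$ be an odd prime. For an integer $j$, we denote by $\sigma(j)$ the $p$-adic
square root of $1+pj$ which lies in $1+p\Z_p$. In fractions with denominator
$q=p^k$, we replace $\sigma(j)$ by any integer congruent to it modulo $q$.

\begin{lemma}
\label{lem:Hankel}
Let $q=p^k$ with $k\ge2$, and let $t$ be an integer with $q\nmid t$. Then there is an
integer $j$ with
$$
0\le j\le4(p+1)^2(k^2+1)\mand
\left\|\frac{t\sigma(j)}{q}\right\|>\frac{1}{4pk}.
$$
\end{lemma}

\begin{proof}
Put
$$
J=k^2+1,\qquad w=(p+1)^2,\qquad Y=4wJ.
$$
If the assertion is false, then for $0\le j\le Y$ there are integers $x_j$ with
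$$
x_j\equiv t\sigma(j)\bmod q\mand 0<|x_j|\le\frac{q}{4pk}.
$$
The coefficients $\binom{1/2}{i}$ are $p$-adic integers. So the binomial series
shows that $x_j\equiv P(j)\bmod q$ for some $P\in\Z[T]$ of degree less than $k$.

Consider the matrix $(x_{i+j})$, where $0\le i<J$ and $0\le j\le Y-J$. It is
congruent modulo $q$ to the integer matrix $(P(i+j))$, which has rank at most $k$.
By the multilinearity of the determinant, each of its minors of order $J$ is
divisible by $q^{J-k}$. On the other hand, by the Hadamard inequality, such a minor
has absolute value at most
$$
\left(\frac{qJ^{1/2}}{4pk}\right)^J\le q^Jp^{-J}<q^{J-k}.
$$
Hence all these minors vanish, and the $J$ rows are linearly dependent.

After we discard vanishing coefficients at both ends, this dependence becomes a linear
recurrence of order less than $J$ with nonzero characteristic roots. Thus, for
$J\le j\le Y-J$ we have $x_j=y(j)$, where
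$$
y(j)=\sum_{\gamma\in\Gamma}P_\gamma(j)\gamma^j,\qquad
\sum_{\gamma\in\Gamma}(1+\deg P_\gamma)<J,
$$
with a finite set $\Gamma\subseteq\C^*$ and nonzero polynomials
$P_\gamma\in\C[T]$. The set $\Gamma$ is not empty, because $x_j\ne0$.

Next, we have $1+p(wj+p+2)=w(1+pj)$, and so
$$
\sigma(wj+p+2)=(p+1)\sigma(j).
$$
Let $J\le j<3J$, so that $J\le wj+p+2\le3wJ\le Y-J$. The integer
$x_{wj+p+2}-(p+1)x_j$ is divisible by $q$ and is less than $q$ in absolute
value. Therefore
\begin{equation}
\label{eq:functional}
y(wj+p+2)=(p+1)y(j)
\end{equation}
for $2J$ consecutive integers $j$. The difference of the two sides
of~\eqref{eq:functional} is an exponential polynomial satisfying a linear recurrence
of order less than $2J$. So~\eqref{eq:functional} holds identically.

By the uniqueness of the representation of an exponential polynomial, every
element of $\Gamma$ is the $w$th power of an element of $\Gamma$. As $\Gamma$ is
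finite, the map $\gamma\mapsto\gamma^w$ is a permutation of $\Gamma$. In particular,
all $\gamma\in\Gamma$ are roots of unity, and
$$
\gamma^{p+2}P_\gamma(wT+p+2)=(p+1)P_{\gamma^w}(T).
$$
Along a cycle of this permutation the polynomials $P_\gamma$ have a common degree
$\delta$. Multiplying the absolute values of the leading coefficients along the
cycle, we obtain $w^\delta=p+1$. This is impossible, since $w=(p+1)^2$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{thm:box}}

Since $r\ge1$, the bound is trivial when $u$ is bounded in terms of $d$. So we may
assume that $u$, and hence also $q$, $M$ and $N$, are large in terms of $d$.
We choose
$$
A=\fl{M^{1/4}},\qquad J=\rf{5dr},\qquad
H=\fl{\min\left\{N,M^{1/(120dr)}\right\}}.
$$
Then $A\ge M^{1/5}$ and $d\le J\le6dr$. Consequently,
\begin{equation}
\label{eq:parameters}
A^4\le M\le q,\qquad A^J\ge M^{dr}=q^d,\qquad H^{4J}\le M^{1/5}\le A.
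\end{equation}
Furthermore, by~\eqref{eq:ru},
\begin{equation}
\label{eq:H large}
\log H\ge\frac{u\log\log q}{240d},
\end{equation}
and in particular $H\ge2$.

We cover $\cN$ by at most $2N/H$ blocks of $H$ consecutive integers. It is enough to
show that each block contains $O_d(H\Delta)$ of the integers to be counted.
Suppose that a block contains such an integer $n_0$. Admissibility is preserved when
we replace $g$ by $g-f(n_0)h$, and when we translate the variable $T$ by an integer.
So it suffices to estimate the cardinality of the set $\cS$ of integers
$1\le n\le H$ for which there is an integer $z_n$ with
$$
h(n)z_n\equiv g(n)\bmod q\mand |z_n|\le q/M.
$$

By~\eqref{eq:parameters}, Lemma~\ref{lem:Pade} applies. Let $U,V,W$ be the
polynomials which it provides. For $n\in\cS$ we have
$$
V(n)z_n-U(n)\equiv W(n)\left(h(n)z_n-g(n)\right)\equiv0\bmod q.
$$
On the other hand, using~\eqref{eq:parameters} and $3J<4^J\le H^{2J}$, we obtain
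$$
|V(n)z_n-U(n)|\le\frac{JH^JA^3q}{M}+\frac{2JH^{2J}q}{A}
\le\frac{3JH^{2J}q}{A}<q.
$$
Thus the congruence is in fact an equation:
\begin{equation}
\label{eq:key}
V(n)z_n=U(n),\qquad n\in\cS.
\end{equation}

Let $G\in\Z[T]$ be a primitive polynomial which is a greatest common divisor of $U$
and $V$ in $\Q[T]$, and write
$$
U=GU_1\mand V=GV_1
$$
with $U_1,V_1\in\Z[T]$. By Lemma~\ref{lem:Pade}~(iii), we have $U_1\ne0$ and
$\deg V_1\ge1$. Hence
$$
\Omega=|\mathrm{Res}(U_1,V_1)|
$$
is a positive integer lying in the ideal $(U_1,V_1)$ of $\Z[T]$. If $n\in\cS$ is not
one of the fewer than $J$ roots of $V$, then~\eqref{eq:key} shows that $V_1(n)$
divides $U_1(n)$. Therefore
\begin{equation}
\label{eq:divides}
V_1(n)\mid\Omega.
\end{equation}

To estimate $\Omega$ we use the Mahler measure $\mu$. It is multiplicative, it is at
least $1$ for a nonzero integer polynomial, and it does not exceed the sum of the
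absolute values of the coefficients. So $\mu(U_1),\mu(V_1)\le2Jq$. Writing the
resultant as a product of differences of roots, we get
$$
\Omega\le2^{\deg U_1\deg V_1}\mu(U_1)^{\deg V_1}\mu(V_1)^{\deg U_1}
\le2^{2J^2}(2Jq)^{3J}.
$$
Since $J\le6d\log q$ and $q$ is large, we have $\log\Omega\le(\log q)^3$.

We can therefore take $L=(\log q)^3$ in~\eqref{eq:Lv}. By~\eqref{eq:H large},
$$
v=\frac{\log H}{3\log\log q}\ge\frac{u}{720d}\ge u^{1/2}\ge2.
$$
Now~\eqref{eq:divides} and Lemma~\ref{lem:divisors}, applied with $D=V_1$, give
$$
\#\cS\ll J+JHv^{-v/5}\ll JHv^{-v/5}\ll_d rHu^{-u/(7200d)}=H\Delta,
$$
as required.

\subsection{Proof of Theorem~\ref{thm:bilinear}}

By the Cauchy inequality,
$$
|S_{f,q}(\cA,\cB;\cM,\cN)|^2\le
\left(\sum_{m\in\cM}|\alpha_m|^2\right)
\sum_{m\in\cM}\left|\,\sideset{}{^*}\sum_{n\in\cN}\beta_n
e\left(\frac{mf(n)}{q}\right)\right|^2.
$$
We apply Lemma~\ref{lem:sieve} to the points $\theta_n=f(n)/q$. By
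Theorem~\ref{thm:box} we can take $Z\ll_dN\Delta$, which gives the result.

\subsection{Proof of Corollary~\ref{cor:ranges}}

By Theorem~\ref{thm:bilinear}, the sum is $O_d(MN\Delta^{1/2})$.

In case~(i) we have $r\le1/\lambda$ and $u\ge\lambda^2\log q/\log\log q$. So
$u\log u\ge\frac12\lambda^2\log q$ once $q$ is large in terms of $\lambda$.

In case~(ii) we have $r\le\log q$ and $u\ge(\log q)^{2\varepsilon}/\log\log q$.

In case~(iii) we have $r\le1/\lambda$ and $u\to\infty$.

This proves the three upper bounds. To see that~(iii) is sharp, let $q$ be a large
prime, and let $\cM$ and $\cN$ be the initial intervals of lengths
$$
M=\rf{q^\lambda}\mand N=\fl{(\log q)^\kappa}.
$$
Let $\cT$ be the set of $n\in\cN$ with no prime divisor exceeding
$y=(\log q)^{1/2}$. By Dickman's theorem, $\#\cT\gg_\kappa N$. The least common
multiple $a$ of the elements of $\cT$ satisfies $a\le N^y=q^{o(1)}$. Thus $f=a/T$ is
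$1$-admissible, and uniformly for $m\in\cM$ and $n\in\cT$ we have
$$
e\left(\frac{am\overline n}{q}\right)=e\left(\frac{m(a/n)}{q}\right)=1+o(1).
$$
Taking $\alpha_m=1$, and taking for $\cB$ the characteristic function of $\cT$, we
obtain $|S_{f,q}(\cA,\cB;\cM,\cN)|\gg_\kappa MN$.

\subsection{Proof of Corollary~\ref{cor:Hooley}}

Put $Y=\fl{q^{\lambda/5}}\le N$. Since
$\overline n-\overline{(n+j)}\equiv j\,\overline{n(n+j)}\bmod q$, the van der Corput
inequality gives
$$
|K_\cN(a,b;q)|^2\ll\frac{N^2}{Y}+\frac NY\sum_{1\le j<Y}
\left|\,\sideset{}{^*}\sum_{n,\,n+j\in\cN}
e\left(\frac{aj\,\overline{n(n+j)}}{q}\right)\right|,
$$
and the right hand side does not depend on $b$.

For $1\le j<Y$, the fraction $j/(T(T+j))$ is $2$-admissible modulo $q$, with
$\rho=j$. We sum over $a\in\cM$ and remove the absolute values by means of weights
$\alpha_a$ of modulus one. Then Corollary~\ref{cor:ranges}~(i), applied for each $j$,
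yields
$$
\sum_{a\in\cM}\max_{b\in\Z}|K_\cN(a,b;q)|^2\ll_\lambda
MN^2\left(q^{-\lambda/5}+q^{-c\lambda^2/2}\right).
$$
The result follows after reducing $c$.

\subsection{Proof of Theorem~\ref{thm:least}}

Choose $1\le m_0<p$ with $m_0\equiv a\bmod p$. By Hensel's lemma, there is an integer
$\omega$ with $\omega^2\equiv am_0\bmod q$. We look for $n$ of the form
$$
n=m_0(1+pj)(1+pl)^2,\qquad j,l\ge0.
$$
For such $n$, a square root of $an$ modulo $q$ is $\omega\sigma(j)(1+pl)$, and it is
congruent to $\omega$ modulo $p$. Thus Lemma~\ref{lem:explicit} gives
\begin{equation}
\label{eq:cos}
\cK(n,a;q)=2\cos\left(2\pi(\varphi_j+l\xi_j)\right),\qquad
\xi_j=\frac{2p\omega\sigma(j)}{q},
\end{equation}
where $\varphi_j$ is a real number which does not depend on $l$.

Let $R=\rf{4\pi/\eta}$. The set of $x\in\R/\Z$ with $2\cos(2\pi x)\in\cI$ contains a
closed arc of length $1/R$. We take $k_0(\eta)=R+2$, which guarantees that $q$ does
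not divide $t=2p\omega R!$. By Lemma~\ref{lem:Hankel}, we can choose $j$ with
$$
0\le j\ll p^2k^2\mand\|R!\,\xi_j\|>\frac{1}{4pk}.
$$
By the Dirichlet approximation theorem, there is an integer $1\le b\le R$ with
$\|b\xi_j\|\le1/R$. Since $b$ divides $R!$, we also have
$$
\|b\xi_j\|>\frac{1}{4pkR!}.
$$

Hence the points $\varphi_j+ib\xi_j$, $0\le i\le4pkR!$, make a full turn around $\R/\Z$
in equal steps of length at most $1/R$. So one of them lies in the above arc.
By~\eqref{eq:cos}, for the corresponding value $l=ib\ll_\eta pk$ we have
$\cK(n,a;q)\in\cI$. Finally,
$$
n\le p(1+pj)(1+pl)^2\ll_\eta p^8k^4,
$$
which completes the proof.

\end{document}
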